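\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dive}{div}

\theoremstyle{plain}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\theoremstyle{remark}
\newtheorem{Rem}[Prop]{Remark}
\allowdisplaybreaks

\begin{document}

\title{\textbf{Polynomial $M$-bodies and a maximum entropy principle\\ for all convex bodies, with applications to volume distribution}}
\author{Claude}
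\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\small
Let $K\subset\R^n$ be a convex body and let $\varepsilon\in(0,1)$, $n\geq C/\varepsilon$. We prove that there is a sublevel set $P$ of a polynomial of degree at most $C\varepsilon^{-4}$, having all the symmetries of $K$, such that $\vol(P)\leq(1+\varepsilon)^n\vol(K)$ and $\vol(K\cap P)\geq(1-\varepsilon)^n\vol(K)$. Thus the constant in Milman's $M$-ellipsoid theorem can be brought arbitrarily close to one by raising the degree, and the degree does not depend on the dimension. It has to grow like a power of $1/\varepsilon$. We also show that the volume radius of any convex body is determined, up to a factor $1+\varepsilon$, by a maximum entropy problem involving Gaussian-weighted moments of bounded order, and that there are only $\exp(n^{\varepsilon^{-\Theta(1)}})$ convex bodies whose mutual intersections have relative volume below $e^{-\varepsilon n}$. For intersections of mixed-norm, Orlicz, Schatten, or tensor-norm balls the number of moment constraints is independent of all dimensions.
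\end{abstract}

\tableofcontents

\section{Introduction and main results}

Precise information about the volume of a high-dimensional convex body usually comes from an explicit model of its uniform distribution. Examples are the representation of the $\ell_p$-ball by independent variables \cite{SZ}, Gibbs measures for Orlicz balls \cite{KP21}, and log-gases for Schatten balls \cite{KPT}. Juhos, Kabluchko, and Prochno \cite{JKP} found such a model for the mixed-norm spaces $\ell_p^m(\ell_q^n)$. They suspected a universal behaviour behind these examples, and they named the absence of a unified theory as the main obstacle to treating more general norms. In this paper we show that, on the exponential scale, one class of models serves all convex bodies: Gibbs measures whose potential is a polynomial of bounded degree.

Two lines of research lead to this question, and we describe them before stating the results.

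\textit{Motivation 1: Milman type results.} By a theorem of V.\,D.\ Milman \cite{Mil} (see \cite{MP} for the non-symmetric case and \cite{Pis89} for a refinement), every convex body $K\subset\R^n$ admits an ellipsoid $\mathcal{E}$, called an $M$-ellipsoid, with
\[
\vol(\mathcal{E})=\vol(K)\qquad\text{and}\qquad\vol(K\cap\mathcal{E})\geq c^n\vol(K),
\]
where $c>0$ is an absolute constant. This constant cannot be close to one. Ellipsoids are sublevel sets of quadratic polynomials, so it is natural to ask what is gained by raising the degree. For John's theorem this has been studied by Barvinok \cite{Bar} and Lasserre \cite{Las}. Barvinok approximates any norm by the $2k$-th root of a form of degree $2k$, within a factor of order $\sqrt{n/k}$ for $k\leq n$; this factor is bounded only when the degree is proportional to the dimension. In the Banach--Mazur distance no description by polynomially many parameters is possible, since the metric entropy of the Banach--Mazur compactum is doubly exponential \cite{Pis15}. We shall see that approximation in volume behaves very differently.

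\textit{Motivation 2: Schechtman--Schmuckenschl\"ager type results and maximum entropy.} Schechtman and Schmuckenschl\"ager \cite{SS} found a threshold in $t$ for the volume of $K\cap tL$ when $K$ and $L$ are $\ell_p$-balls. Their result has been extended, one family at a time, to Schatten, Orlicz, mixed-norm, and Lorentz balls \cite{KPT,KP21,JKP,MaP}. The underlying volume asymptotics can be read as maximum entropy principles, a viewpoint made explicit by Kabluchko and Prochno \cite{KP21}: the logarithmic volume of an Orlicz ball is, to leading order, the largest entropy compatible with one moment constraint. For general convex bodies the known statement of this kind is the slicing theorem of Klartag and Lehec \cite{KL}. In its entropic form \cite{BM} it says that the largest entropy compatible with the first two moments of $K$ exceeds $\log\vol(K)$ by at most $Cn$. This error has the same order as the quantity of interest, and one would like to reduce it to $\varepsilon n$.

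\subsubsection*{The mathematical setup}

A \emph{convex body} is a compact convex set with nonempty interior. We write $\Pol_k$ for the space of real polynomials on $\R^n$ of degree at most $k$. For Borel sets $A,B\subset\R^n$ of finite positive volume put
\[
\varrho(A,B):=\frac1n\log\frac{\max\{\vol(A),\vol(B)\}}{\vol(A\cap B)}\in[0,\infty].
\]
In this notation Milman's theorem reads $\varrho(K,\mathcal{E})\leq C$. Here and below $c,C$ are positive absolute constants, whose values may change from line to line.

The entropy of a random vector $Y$ with density $f$ is $h(Y):=-\int f\log f$. Let $K$ be a convex body whose uniform distribution has mean $b$ and covariance matrix $\Sigma$. For $\tau\in(0,1]$ we denote by $Z_K^\tau$ a random vector with density proportional to
\[
x\mapsto\exp\Bigl(-\frac\tau2\langle\Sigma^{-1}(x-b),x-b\rangle\Bigr)\mathbf{1}_K(x).
\]
Its moments are the \emph{weighted moments} of $K$. A \emph{symmetry} of $K$ is an affine bijection of $\R^n$ which maps $K$ onto itself.

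\subsection{Main results---a polynomial majorant of the entropy}

Our first result takes the place of an explicit probabilistic representation. It provides a polynomial whose expectation dominates the entropy of every random vector, with near equality for $Z_K^\tau$.

\begin{Prop}\label{prop:majorant}
Let $K\subset\R^n$ be a convex body, $\tau\in(0,1]$, and $m\in\N$. There is $p\in\Pol_{2m}$, invariant under all symmetries of $K$, with the following properties.
\begin{enumerate}
\item[(a)] $h(Y)\leq\E[p(Y)]$ for every random vector $Y$ with a density and $\E|Y|^{2m}<\infty$. In particular, $\int_{\R^n}e^{-p}\leq1$.
\item[(b)] $\E[p(Z_K^\tau)]\leq h(Z_K^\tau)+Cn(\tau m)^{-1/3}$.
\end{enumerate}
\end{Prop}

The polynomial is given by the explicit formula \eqref{eq:p} below. Its construction is modelled on the comparison of free entropies by Biane, Capitaine, and Guionnet \cite{BCG} and on Jekel's treatment of convex matrix models \cite{Jek}, where Fisher information along the heat flow is tested against polynomials. To carry this out for an arbitrary convex body we use two recent theorems: the solution of the Kannan--Lov\'asz--Simonovits (KLS) conjecture \cite{BKL,BaK}, and a polynomial approximation theorem for strongly log-concave measures \cite{GR}.

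\subsection{Main results---polynomial $M$-bodies and the maximum entropy principle}

The next theorem is the higher-degree version of Milman's theorem.

\begin{Thm}[polynomial $M$-bodies]\label{thm:A}
Let $K\subset\R^n$ be a convex body and let $k\geq2$. There is a polynomial of degree at most $k$, invariant under all symmetries of $K$, which has a sublevel set $P$ with
\[
\vol(K\cap P)\geq c\,\exp\bigl(-Cnk^{-1/4}\bigr)\max\{\vol(K),\vol(P)\}.
\]
In particular, if $\varepsilon\in(0,1)$ and $n\geq C/\varepsilon$, then degree $C\varepsilon^{-4}$ suffices for
\[
\vol(P)\leq(1+\varepsilon)^n\vol(K)\qquad\text{and}\qquad\vol(K\cap P)\geq(1-\varepsilon)^n\vol(K).
\]
\end{Thm}

We now state the maximum entropy principle. It shows that weighted moments of bounded order determine the volume radius, and hence the isotropic constant, to any prescribed accuracy.

\begin{Thm}[maximum entropy principle]\label{thm:B}
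Let $K\subset\R^n$ be a convex body, $k\geq2$, and $\tau:=k^{-1/4}$. Let $H_k(K)$ be the supremum of $h(Y)$ over all random vectors $Y$ with a density and $\E|Y|^k<\infty$ such that
\begin{equation}\label{eq:constraints}
\E[f(Y)]=\E[f(Z_K^\tau)]\qquad\text{for all }f\in\Pol_k.
\end{equation}
Then
\[
\bigl|H_k(K)-\log\vol(K)\bigr|\leq Cnk^{-1/4}.
\]
The same holds if \eqref{eq:constraints} is imposed only for those $f\in\Pol_k$ which are invariant under a given group of symmetries of $K$.
\end{Thm}

\subsection{Main results---the number of convex bodies}

Let $\mathcal{K}_n$ be the class of convex bodies of volume at least one contained in $[-n^2,n^2]^n$. By John's theorem every convex body in $\R^n$ has an affine image in $\mathcal{K}_n$. Let $N_n(\varepsilon)$ be the largest cardinality of a subfamily of $\mathcal{K}_n$ in which $\varrho(K,L)\geq\varepsilon$ for all $K\neq L$. Further, let
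\[
\Delta_k:=\limsup_{n\to\infty}\ \sup_{K}\ \inf_{p\in\Pol_k}\varrho\bigl(K,\{p\leq0\}\bigr),
\]
where $K$ ranges over the convex bodies in $\R^n$, and only sublevel sets of finite positive volume are admitted.

\begin{Thm}[counting and optimality]\label{thm:C}
\leavevmode
\begin{enumerate}
\item[(a)] For every $\varepsilon\in(0,c)$ and all $n\geq n_0(\varepsilon)$,
\[
\exp\bigl(n^{c\varepsilon^{-1/7}}\bigr)\leq N_n(\varepsilon)\leq\exp\bigl(n^{C\varepsilon^{-4}}\bigr).
\]
\item[(b)] For every $k\geq2$ we have $ck^{-7}\leq\Delta_k\leq Ck^{-1/4}$.
\end{enumerate}
Both lower bounds are attained with origin-symmetric bodies.
\end{Thm}

So at a fixed volumetric accuracy a convex body carries a polynomial amount of information, whereas in the Banach--Mazur distance it carries an exponential amount. By (b), the polynomial relation between degree and accuracy in Theorem~\ref{thm:A} is the correct one, up to the value of the exponent.

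\subsection{Applications---volume distribution in intersections of symmetric bodies}

Let $n=n_1\cdots n_d$ and identify $\R^n$ with the space of real arrays of format $n_1\times\dots\times n_d$. Call a set \emph{exchangeable} if it is invariant under permuting the values of each of the $d$ indices separately. The unit balls of all symmetric norms are exchangeable. So are those of mixed norms of any order, of unitarily invariant norms of rectangular matrices, and of operator and tensor norms formed from symmetric norms. Let $f_1,\dots,f_r$ be the sums over the orbits of the monomials of degree at most $k$ under these permutations. This list depends only on $k$ and on the format.

\begin{Cor}\label{cor:sym}
We have $r\leq(k^d+1)^k$, whatever the values of $n_1,\dots,n_d$. Let $K,L$ be exchangeable convex bodies and let $t>0$ be such that $M:=K\cap tL$ has nonempty interior. Let $k\geq2$ and $\tau:=k^{-1/4}$.
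\begin{enumerate}
\item[(a)] There is $a\in\R^r$ with $\varrho\bigl(M,\{\sum_ja_jf_j\leq0\}\bigr)\leq C(k^{-1/4}+n^{-1})$.
\item[(b)] With $\mu_j:=\E[f_j(Z_M^\tau)]$,
\[
\biggl|\,\log\vol(K\cap tL)-\inf_{a\in\R^r}\Bigl\{\log\int_{\R^n}e^{-\sum_ja_jf_j}+\sum_{j=1}^ra_j\mu_j\Bigr\}\biggr|\leq Cnk^{-1/4}.
\]
\end{enumerate}
\end{Cor}

Part (b) is the general counterpart of the one-constraint formula for Orlicz balls in \cite{KP21}.

\begin{Rem}
Our results concern the exponential order of volumes of convex sets. They do not decide the value of a limit exactly at an intersection threshold, and they do not cover the non-convex mixed-norm balls treated in \cite{JKP}. The set $P$ in Theorem~\ref{thm:A} is not claimed to be convex. We do not know whether it can be chosen convex, whether the Gaussian weight can be dropped from Theorem~\ref{thm:B} at the price of a slower rate, or what the true exponent in Theorem~\ref{thm:C} is.
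\end{Rem}

\section{Notation and preliminaries}

This section fixes the notation, recalls the known results that we use, and establishes the auxiliary estimates.

\subsection{Notation}

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|_{\mathrm{op}}$ for the operator norm of a matrix, and $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm of a tensor. For a scalar or vector-valued random variable, $\|\xi\|_2:=(\E|\xi|^2)^{1/2}$. The letter $G$ always denotes a standard Gaussian vector in $\R^n$. Given a random vector $Y$ and $s>0$, we put $Y_s:=Y+\sqrt s\,G$, with $G$ independent of $Y$.

A convex body is \emph{isotropic} if its uniform distribution has mean zero and covariance matrix $I$. Every convex body has an isotropic affine image, and all symmetries of an isotropic body are orthogonal maps.

A random vector $Y$ has \emph{Poincar\'e constant at most $\alpha$} if $\Var f(Y)\leq\alpha\,\E|\nabla f(Y)|^2$ for all locally Lipschitz $f$ with $\E f(Y)^2<\infty$. It is \emph{$\alpha^{-1}$-strongly log-concave} if it has a density $e^{-V}$ such that $V(x)-|x|^2/(2\alpha)$ is convex, the value $+\infty$ being allowed.

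\subsection{Log-concave measures and the heat flow}

The following facts are standard; see \cite{BGL,SW}.

If $Y$ is $\alpha^{-1}$-strongly log-concave, then its Poincar\'e constant is at most $\alpha$ (the Brascamp--Lieb inequality), and $\Prob[f(Y)\geq\E f(Y)+u]\leq e^{-u^2/(2\alpha)}$ for $1$-Lipschitz $f$ and $u>0$. Moreover, $Y_s$ is $(\alpha+s)^{-1}$-strongly log-concave.

Let $Y$ be any random vector with a density and $\E|Y|^2<\infty$. Then $Y_s$ has a smooth positive density $e^{-V_s}$, and
\begin{equation}\label{eq:score}
\nabla V_s(Y_s)=\frac{\E[G\mid Y_s]}{\sqrt s},\qquad\nabla^2V_s(Y_s)=\frac Is-\frac{\Cov(Y\mid Y_s)}{s^2}.
\end{equation}
The Fisher information $J(Y_s):=\E|\nabla V_s(Y_s)|^2$ is at most $n/s$. If $Y$ is log-concave, then $0\preceq\nabla^2V_s\preceq I/s$ and $J(Y_s)=\E\Delta V_s(Y_s)$. De Bruijn's identity states that
\begin{equation}\label{eq:debruijn}
\frac{\dif}{\dif s}h(Y_s)=\frac12J(Y_s)\quad(s>0),\qquad h(Y_s)\downarrow h(Y)\quad(s\downarrow0).
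\end{equation}
Let $q$ be a vector field with components in $\Pol_m$, and suppose that $\E|Y|^{2m}<\infty$. By \eqref{eq:score} and Gaussian integration by parts, $\E\langle\nabla V_s,q\rangle(Y_s)=\E\dive q(Y_s)$. Hence
\begin{equation}\label{eq:test}
\E\bigl[(2\dive q-|q|^2)(Y_s)\bigr]=J(Y_s)-\E\bigl|(\nabla V_s-q)(Y_s)\bigr|^2.
\end{equation}

We shall use the following two results. The first is the KLS theorem, see \cite[Theorem~1.1]{BKL} and also \cite{BaK}.

\begin{Prop}\label{prop:kls}
The uniform distribution on an isotropic convex body has Poincar\'e constant at most $C_P$, where $C_P$ is an absolute constant.
\end{Prop}

The second was announced by Bizeul as joint work with Klartag, and continues their paper \cite{BK}. It appears with the sharp constant in \cite{GR}; see also \cite[Theorem~40]{Sc}. We need only the following form, whose proof is recalled in the Appendix.

\begin{Prop}\label{prop:jackson}
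Let $Y$ be $\alpha^{-1}$-strongly log-concave, let $f\colon\R^n\to\R$ be Lipschitz, and let $m\geq1$. Then
\[
\inf_{q\in\Pol_m}\E\bigl[(f-q)(Y)^2\bigr]\leq\frac{C\alpha}{m}\,\E|\nabla f(Y)|^2.
\]
\end{Prop}

\subsection{Auxiliary tools and results}

The aim of this subsection is Lemma~\ref{lem:fisher}. It says that a small Gaussian perturbation changes the entropy of an isotropic body by a small multiple of $n$, uniformly over all bodies. Estimates in this spirit go back to Pisier's regular $M$-ellipsoids \cite{Pis89}.

\begin{Lem}\label{lem:taylor}
Let $Y$ have finite moments of all orders and Poincar\'e constant at most $\alpha$. Let $u$ be a measurable function of polynomial growth, $s>0$, and $f(x):=\E u(x+\sqrt s\,G)$. For every $j\geq1$ there is $q\in\Pol_{j-1}$ such that $\E\nabla^i(f-q)(Y)=0$ for $0\leq i<j$ and
\[
\|(f-q)(Y)\|_2^2\leq j!\,(\alpha/s)^j\,\|u(Y_s)\|_2^2.
\]
\end{Lem}

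\begin{proof}
The conditions on $q$ form a triangular linear system, which is solved starting from the coefficients of highest degree. Applying the Poincar\'e inequality $j$ times gives
\[
\|(f-q)(Y)\|_2^2\leq\alpha^j\,\E\|\nabla^jf(Y)\|_{\HS}^2.
\]
We have $\nabla^jf(x)=s^{-j/2}\,\E[u(x+\sqrt s\,G)\,\mathrm{He}_j(G)]$, where $\mathrm{He}_j$ is the Hermite tensor of order $j$. It satisfies $\E\langle T,\mathrm{He}_j(G)\rangle^2=j!\,\|T\|_{\HS}^2$ for symmetric tensors $T$. By the Cauchy--Schwarz inequality, $\|\nabla^jf(x)\|_{\HS}^2\leq j!\,s^{-j}\,\E u(x+\sqrt s\,G)^2$, and the claim follows.
\end{proof}

Next we show that a Gaussian vector lies close to a fixed dilate of any isotropic body.

\begin{Lem}\label{lem:coupling}
Let $K$ be an isotropic convex body, $t\in(0,1]$, and $\lambda:=(1+t)/\sqrt t$. There is a $K$-valued random vector $A$, defined jointly with $G$, such that
\[
\E|A|^2\leq n\qquad\text{and}\qquad\E|G-\lambda A|^2\leq Ctn.
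\]
\end{Lem}

\begin{proof}
Let $X$ be uniform on $K$ and independent of $G$. Put $Y:=X+G/\sqrt t$ and $A:=\E[X\mid Y]$. Then $A\in K$ and $\E|A|^2\leq n$.

Let $u$ have polynomial growth, and apply Lemma~\ref{lem:taylor} to $X$ with $s=1/t$, $j=2$, and $\alpha=C_P$. The affine function $q$ has gradient $\E\nabla f(X)=\sqrt t\,\E[u(Y)G]$. By isotropy,
\[
\E[X_iu(Y)]=\E[X_if(X)]=\sqrt t\,\E[G_iu(Y)]+\E[X_i(f-q)(X)].
\]
Therefore $|\E[(X_i-\sqrt t\,G_i)u(Y)]|\leq\sqrt2\,C_Pt\,\|u(Y)\|_2$.

Since $\sqrt t\,G=t(Y-X)$, we have $\E[X-\sqrt t\,G\mid Y]=(1+t)A-tY$. We take for $u(Y)$ the $i$-th coordinate of this vector and sum over $i$. This yields
\[
\|(1+t)A-tY\|_2\leq\sqrt2\,C_Pt\sqrt n.
\]
Divide by $\sqrt t$ and use $\sqrt t\,Y=G+\sqrt t\,X$ to obtain $\|G-\lambda A\|_2\leq(1+\sqrt2\,C_P)\sqrt{tn}$.
\end{proof}

\begin{Lem}\label{lem:fisher}
Let $K$ be an isotropic convex body, $\tau\in(0,1]$, and $Z:=Z_K^\tau$. For all $s>0$,
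\[
J(Z_s)\leq Cns^{-2/3}\qquad\text{and}\qquad h(Z_s)\leq h(Z)+Cns^{1/3}.
\]
\end{Lem}

\begin{proof}
The second inequality follows from the first by \eqref{eq:debruijn}. For $s\geq1$ the first follows from $J(Z_s)\leq n/s$, so assume $s<1$. Take $(G,A)$ as in Lemma~\ref{lem:coupling} with $t=s^{1/3}$, independent of $Z$. Realize $Z_s=Z+\sqrt s\,G$ with this $G$, and set
\[
M:=\E[G\mid Z_s],\qquad W:=\E[A\mid Z_s].
\]
Then $\E|M|^2=sJ(Z_s)$ by \eqref{eq:score}. Also $W\in K$ and $\E|W|^2\leq n$.

Given $Z_s=y$, the density of $Z$ is proportional to $e^{-U}\mathbf 1_K$, where $U(x)=\frac\tau2|x|^2+\frac1{2s}|x-y|^2$. For $w\in K$ the field $x-w$ has nonnegative outer normal component on $\partial K$, because $K$ is convex. The divergence theorem gives $\int_K\dive\bigl((x-w)e^{-U}\bigr)\geq0$, that is,
\[
\E\bigl[\langle Z-w,\nabla U(Z)\rangle\bigm|Z_s=y\bigr]\leq n.
\]
Here $\nabla U(Z)=\tau Z-G/\sqrt s$. We choose $w=W$, which is a function of $Z_s$, and take expectations. Using $\E\langle Z,G\rangle=0$ and $\langle Z-W,Z\rangle\geq-|W|^2/4$ we get
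\[
\E\langle W,G\rangle\leq\sqrt s\,\Bigl(n+\frac\tau4\,\E|W|^2\Bigr)\leq\frac54\,n\sqrt s.
\]
Now $\E\langle M,A\rangle=\E\langle M,W\rangle=\E\langle G,W\rangle$ and $\lambda\leq2/\sqrt t$. Consequently,
\[
\E|M|^2=\E\langle M,G\rangle=\lambda\,\E\langle M,A\rangle+\E\langle M,G-\lambda A\rangle\leq\frac52\,n\sqrt{\frac st}+\frac12\,\E|M|^2+Ctn.
\]
As $\sqrt{s/t}=t=s^{1/3}$, we conclude that $sJ(Z_s)\leq Cns^{1/3}$.
\end{proof}

\section{Proofs of the approximation theorems}

We begin with the polynomial majorant and then derive Theorems~\ref{thm:A} and~\ref{thm:B} and Corollary~\ref{cor:sym}. Under an affine bijection with linear part $T$, both entropy and logarithmic volume change by $\log|\det T|$, while the degree of a polynomial is preserved. In the first two subsections we may therefore assume that $K$ is isotropic.

We write $Z:=Z_K^\tau$. If $X$ is uniform on $K$, then $Z$ has density
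\begin{equation}\label{eq:phi}
\varphi(x)=\frac{e^{-\tau|x|^2/2}\,\mathbf 1_K(x)}{\beta\vol(K)},\qquad\beta:=\E e^{-\tau|X|^2/2}\in[e^{-\tau n/2},1],
\end{equation}
where the lower bound on $\beta$ is Jensen's inequality. The weight decreases in $|x|$, so $\E|Z|^2\leq\E|X|^2=n$. Moreover,
\begin{equation}\label{eq:hZ}
\log\vol(K)-\frac{\tau n}2\leq h(Z)\leq\log\vol(K).
\end{equation}

\subsection{Proof of the polynomial majorant}

\begin{proof}[Proof of Proposition~\ref{prop:majorant}]
Put $\alpha:=1/\tau\geq1$, $\sigma:=\alpha/m$, and $S:=\alpha+m$. The vector $Z$ is $\alpha^{-1}$-strongly log-concave. Let $e^{-V_s}$ be the density of $Z_s$. Let $q_s$ be the orthogonal projection of $\nabla V_s$, in $L^2(e^{-V_s})$, onto the vector fields with components in $\Pol_m$. By \eqref{eq:test}, the coefficients of $q_s$ solve a nonsingular linear system whose entries are linear combinations of moments of $Z_s$ of order at most $2m$. In particular they are continuous in $s$. Define
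\begin{equation}\label{eq:p}
p(x):=\frac n2\log(2\pi eS)+\frac{|x|^2}{2S}-\frac12\int_\sigma^S\E\Bigl[\bigl(2\dive q_s-|q_s|^2\bigr)(x+\sqrt s\,G)\Bigr]\,\dif s.
\end{equation}
Then $p\in\Pol_{2m}$. If $O$ is a symmetry of $K$, then $V_s\circ O=V_s$. Uniqueness of the projection gives $q_s(Ox)=Oq_s(x)$, and so $p\circ O=p$.

(a) Let $Y$ be as in the statement. Comparing $Y_S$ with the Gaussian density of covariance $SI$ gives
\[
h(Y_S)\leq\frac n2\log(2\pi S)+\frac{\E|Y_S|^2}{2S}=\frac n2\log(2\pi eS)+\frac{\E|Y|^2}{2S}.
\]
By \eqref{eq:test} we have $J(Y_s)\geq\E[(2\dive q_s-|q_s|^2)(Y_s)]$. Hence \eqref{eq:debruijn} yields
\[
h(Y)\leq h(Y_\sigma)=h(Y_S)-\frac12\int_\sigma^SJ(Y_s)\,\dif s\leq\E[p(Y)].
\]
If $Y$ has density proportional to $e^{-p}$ on a ball $B$, then $h(Y)-\E[p(Y)]=\log\int_Be^{-p}$. Letting $B$ increase to $\R^n$ shows that $\int e^{-p}\leq1$.

(b) Put $\gamma(s):=\E|(\nabla V_s-q_s)(Z_s)|^2$. By \eqref{eq:test} and \eqref{eq:debruijn},
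\[
\E[p(Z)]=\frac n2\log(2\pi eS)+\frac{\E|Z|^2}{2S}-h(Z_S)+h(Z_\sigma)+\frac12\int_\sigma^S\gamma(s)\,\dif s.
\]
We have $h(Z_S)\geq h(\sqrt S\,G)=\frac n2\log(2\pi eS)$ and $\E|Z|^2/S\leq n/m$. Together with Lemma~\ref{lem:fisher} this gives
\begin{equation}\label{eq:gap}
\E[p(Z)]\leq h(Z)+Cn\sigma^{1/3}+\frac nm+\frac12\int_\sigma^\infty\gamma(s)\,\dif s.
\end{equation}
The vector $Z_s$ is $(\alpha+s)^{-1}$-strongly log-concave, and $\nabla V_s$ is Lipschitz. Apply Proposition~\ref{prop:jackson} to each component of $\nabla V_s(y)-\kappa y$, where $\kappa\in\R$ is arbitrary. Since linear functions belong to $\Pol_m$,
\[
\gamma(s)\leq\frac{C(\alpha+s)}m\,\E\|\nabla^2V_s(Z_s)-\kappa I\|_{\HS}^2.
\]

\textit{Case $s\leq\alpha$:} We take $\kappa=0$. From $0\preceq\nabla^2V_s\preceq I/s$ we get $\|\nabla^2V_s\|_{\HS}^2\leq\Delta V_s/s$. By Lemma~\ref{lem:fisher},
\[
\gamma(s)\leq\frac{C\alpha}{m}\cdot\frac{J(Z_s)}s\leq Cn\sigma s^{-5/3},\qquad\text{so}\qquad\int_\sigma^\alpha\gamma(s)\,\dif s\leq Cn\sigma^{1/3}.
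\]

\textit{Case $s>\alpha$:} We take $\kappa=1/s$. The conditional law of $Z$ given $Z_s$ is $\alpha^{-1}$-strongly log-concave, so its covariance matrix is at most $\alpha I$. By \eqref{eq:score},
\[
\gamma(s)\leq\frac{Cs}{m}\cdot\frac{n\alpha^2}{s^4},\qquad\text{so}\qquad\int_\alpha^\infty\gamma(s)\,\dif s\leq\frac{Cn}m.
\]
We insert both bounds into \eqref{eq:gap}. Since $1/m\leq\sigma^{1/3}=(\tau m)^{-1/3}$, assertion (b) follows.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}

Let $k\geq2$, $\tau:=k^{-1/4}$, and $m:=\lfloor k/2\rfloor$. Then $(\tau m)^{-1/3}\leq C\tau$. The polynomial $p\in\Pol_k$ from Proposition~\ref{prop:majorant} therefore satisfies
\begin{equation}\label{eq:near}
\E[p(Z)]\leq h(Z)+C_1\tau n
\end{equation}
with an absolute constant $C_1$.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $\xi:=p(Z)+\log\varphi(Z)$. By \eqref{eq:near} we have $\E\xi\leq C_1\tau n$. Also $\E e^{-\xi}=\int_Ke^{-p}\leq1$, so the negative part of $\xi$ has expectation at most one. Hence $\E\max\{\xi,0\}\leq C_1\tau n+1$. By Markov's inequality, each of the events
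\[
\xi\leq4C_1\tau n+4\qquad\text{and}\qquad|Z|^2\leq4n
\]
has probability at least $3/4$. On the second event \eqref{eq:phi} gives $-\log\varphi(Z)\leq\log\vol(K)+2\tau n$. Put
\[
\Lambda:=\log\vol(K)+(4C_1+2)\tau n+4\qquad\text{and}\qquad P:=\{p\leq\Lambda\}.
\]
On the intersection of the two events $Z$ belongs to $P$, so $\Prob[Z\in P]\geq1/2$. Since $\varphi\leq e^{\tau n/2}/\vol(K)$, we obtain
\[
\vol(K\cap P)\geq\tfrac12e^{-\tau n/2}\vol(K).
\]
On the other hand,
\[
\vol(P)\leq e^\Lambda\int e^{-p}\leq e^{4+(4C_1+2)\tau n}\vol(K).
\]
These two inequalities prove the first assertion, which says that $\varrho(K,P)\leq C(k^{-1/4}+n^{-1})$. For the second, choose the constants so that this is at most $\varepsilon/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The choice $Y=Z$ shows that $H_k(K)\geq h(Z)$. The polynomial $p$ is invariant under every symmetry of $K$, so in either version of the theorem each admissible $Y$ satisfies $\E[p(Y)]=\E[p(Z)]$. By Proposition~\ref{prop:majorant}(a) and \eqref{eq:near}, $h(Y)\leq h(Z)+C_1\tau n$. It remains to apply \eqref{eq:hZ}.
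\end{proof}

\subsection{Proof of the corollary}

\begin{proof}[Proof of Corollary~\ref{cor:sym}]
A monomial of degree at most $k$ involves at most $k$ values of each index. Its orbit therefore contains a monomial in the variables indexed by $\{1,\dots,k\}^d$, and there are at most $(k^d+1)^k$ such monomials. This bounds $r$.

The polynomials $f_1,\dots,f_r$ span the invariant elements of $\Pol_k$, including the constants, and $M$ is an exchangeable convex body. So (a) follows from Theorem~\ref{thm:A}.

For (b), Gibbs' inequality shows that the expression in braces is at least $h(Z_M^\tau)$ for every $a$. If $\sum_ja_jf_j$ is the polynomial of Proposition~\ref{prop:majorant} for $M$, then it is at most $h(Z_M^\tau)+C_1\tau n$, by $\int e^{-p}\leq1$ and \eqref{eq:near}. Now use \eqref{eq:hZ}.
\end{proof}

\section{Proof of the counting theorem}

We first show that polynomials of a given degree can approximate only a limited number of well-separated bodies. Then we construct a large separated family. Theorem~\ref{thm:C} follows by combining these two facts with Theorem~\ref{thm:A}.

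\subsection{Counting polynomial sublevel sets}

\begin{Lem}\label{lem:count}
Let $\eta\in(0,1]$ and $n\geq5/\eta$. Let $K_1,\dots,K_N\in\mathcal K_n$ satisfy $\varrho(K_i,K_j)\geq6\eta$ for $i\neq j$. Suppose that for each $i$ there is $p_i\in\Pol_k$ with $\varrho(K_i,\{p_i\leq0\})\leq\eta$. Then
\[
\log N\leq C(n+1)^k\,n\log n.
\]
\end{Lem}

\begin{proof}
Let $Q:=[-n^2,n^2]^n$ and $D:=\dim\Pol_k\leq(n+1)^k$. The sets $\{p\leq0\}$, $p\in\Pol_k$, form a class of Vapnik--Chervonenkis dimension at most $D$ \cite{Dud}. By Haussler's theorem \cite{Hau}, for any probability measure and any $\delta\in(0,1)$ such a class has a $\delta$-net of cardinality at most $e(D+1)(2e/\delta)^D$, distance being the measure of the symmetric difference. We apply this to the uniform distribution on $Q$. It yields a family of at most $\exp(CDn\log n)$ subsets of $Q$ such that every set $\{p\leq0\}\cap Q$ differs from one of them by a set of volume at most $\frac12e^{-\eta n}$.

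Assign to each $i$ a member of this family that approximates $\{p_i\leq0\}\cap Q$. Fix a member $S$, and let $\mathcal I$ be the set of indices assigned to it. Since $\vol(K_i)\geq1$, we have for $i\in\mathcal I$
\[
\vol(K_i\cap S)\geq\tfrac12e^{-\eta n}\vol(K_i)\qquad\text{and}\qquad\vol(S)\leq2e^{\eta n}\vol(K_i).
\]
Let $\nu$ be the uniform distribution on $S$ and put $a:=\frac14e^{-2\eta n}$. For distinct $i,j\in\mathcal I$ it follows that
\[
\nu(K_i)\geq a\qquad\text{and}\qquad\nu(K_i\cap K_j)\leq2e^{-5\eta n}\leq a^2/2,
\]
where the last step uses $\eta n\geq5$. Put $F:=\sum_{i\in\mathcal I}\mathbf 1_{K_i}$ and $w:=\int F\,\dif\nu\geq a|\mathcal I|$. Then
\[
w^2\leq\int F^2\,\dif\nu\leq w+\frac{a^2|\mathcal I|^2}2\leq w+\frac{w^2}2.
\]
So $w\leq2$ and $|\mathcal I|\leq8e^{2\eta n}$. Summing over $S$ proves the lemma.
\end{proof}

\subsection{A large separated family}

We need a lower bound for the variance of a polynomial, obtained by iterating the Cram\'er--Rao argument.

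\begin{Lem}\label{lem:CR}
Let $Y$ have density proportional to $e^{-V}$, where $V$ is smooth and $b_0I\preceq\nabla^2V\preceq bI$ for some $b\geq b_0>0$. If $F$ is a polynomial of degree $k\geq1$, then
\[
\Var F(Y)\geq\frac{\|\nabla^kF\|_{\HS}^2}{k!\,b^k}.
\]
\end{Lem}

\begin{proof}
We may assume $\E F(Y)=0$. Put $a_j:=\E\|\nabla^jF(Y)\|_{\HS}^2$, so that $a_0,\dots,a_k>0$ and $a_{k+1}=0$. Let $\mathcal L:=\Delta-\langle\nabla V,\nabla\rangle$. For a polynomial $g$, integration by parts and Bochner's formula give, with all functions evaluated at $Y$,
\[
\E|\nabla g|^2=-\E[g\,\mathcal Lg],\qquad\E(\mathcal Lg)^2\leq\E\|\nabla^2g\|_{\HS}^2+b\,\E|\nabla g|^2.
\]
Sum over the entries $g$ of $\nabla^jF$ and use the Cauchy--Schwarz inequality to get $a_{j+1}^2\leq a_j(a_{j+2}+ba_{j+1})$. Thus $a_{j+1}/a_j\leq a_{j+2}/a_{j+1}+b$ for $0\leq j<k$. By descending induction, $a_{j+1}/a_j\leq(k-j)b$. The product of these inequalities is $a_k\leq k!\,b^ka_0$.
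\end{proof}

\begin{Lem}\label{lem:family}
There is an absolute constant $c_0\in(0,1)$ with the following property. For even $k\geq2$ and all $n\geq n_0(k)$, the class $\mathcal K_n$ contains at least $\exp(n^k/(10\,k!))$ origin-symmetric bodies such that $\varrho(K,K')\geq c_0k^{-7}$ for any two of them.
\end{Lem}

\begin{proof}
Throughout, $k$ is fixed and $n$ is large.

\textit{Step 1: choice of polynomials.} Put $\ell:=\binom nk$. For a vector $\omega\in\{-1,1\}^\ell$, indexed by the $k$-element subsets $T$ of $\{1,\dots,n\}$, define
\[
F_\omega(x):=\Bigl(\frac{k!}{n^k}\Bigr)^{1/2}\sum_{T}\omega_T\prod_{i\in T}x_i,\qquad R_\omega:=\max_{|x|\leq\sqrt n}|F_\omega(x)|.
\]
By Banach's theorem \cite{Ban}, a homogeneous polynomial on a Euclidean space has the same norm as the associated symmetric multilinear form. Hence
\begin{equation}\label{eq:banach}
|\nabla F_\omega(x)|\leq kR_\omega\frac{|x|^{k-1}}{n^{k/2}},\qquad\|\nabla^2F_\omega(x)\|_{\mathrm{op}}\leq k^2R_\omega\frac{|x|^{k-2}}{n^{k/2}}.
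\end{equation}
In particular, $R_\omega$ is at most twice the maximum of $|F_\omega|$ over a $\frac{\sqrt n}{2k}$-net of the ball of radius $\sqrt n$. Such a net can be chosen with at most $(5k)^n$ points.

For $|x|\leq\sqrt n$ we have $\frac{k!}{n^k}\sum_T\prod_{i\in T}x_i^2\leq1$. By Hoeffding's inequality and a union bound, at least half of all $\omega$ satisfy $R_\omega\leq C\sqrt{nk}$. A Hamming ball of radius $\ell/4$ has at most $2^\ell e^{-\ell/8}$ elements. So we can choose a set $\Omega$ of such vectors, with pairwise Hamming distances at least $\ell/4$, for which
\[
|\Omega|\geq\tfrac12e^{\ell/8}\geq\exp\bigl(n^k/(10\,k!)\bigr).
\]

\textit{Step 2: convex potentials.} Let $\chi\colon[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1+2/k]$ and to $0$ on $[1+3/k,\infty)$, with $|\chi'|\leq Ck$ and $|\chi''|\leq Ck^2$. For $\omega\in\Omega$ put
\[
V_\omega(x):=\frac{|x|^2}2+\delta\sqrt n\,F_\omega(x)\,\chi\Bigl(\frac{|x|}{\sqrt n}\Bigr),\qquad\delta:=c_1k^{-7/2}.
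\]
By \eqref{eq:banach} and $(1+3/k)^k\leq e^3$, the Hessian of the second term has operator norm at most $C\delta k^{5/2}$. We fix the absolute constant $c_1\in(0,1)$ so small that
\begin{equation}\label{eq:hess}
\Bigl(1-\frac1{2k}\Bigr)I\preceq\nabla^2V_\omega\preceq\Bigl(1+\frac1{2k}\Bigr)I.
\end{equation}
The function $V_\omega$ is even and vanishes at the origin. Let $g_\omega$ be the probability density proportional to $e^{-V_\omega}$.

\textit{Step 3: separation of the densities.} Fix distinct $\omega,\omega'\in\Omega$ and put $U:=V_{\omega'}-V_\omega$. For $\theta\in[0,1]$ let $Y^\theta$ have density proportional to $e^{-V_\omega-\theta U}$. This potential is even and also satisfies \eqref{eq:hess}. The identity $\E\langle Y^\theta,\nabla(V_\omega+\theta U)(Y^\theta)\rangle=n$ gives
\[
\E|Y^\theta|^2\leq\frac{n}{1-1/(2k)}\leq\Bigl(1+\frac1k\Bigr)n.
\]
By Gaussian concentration, $\Prob[|Y^\theta|>(1+2/k)\sqrt n]\leq e^{-n/(2k^2)}$.

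On the ball of radius $(1+2/k)\sqrt n$ the function $U$ equals the polynomial $\widetilde U:=\delta\sqrt n\,(F_{\omega'}-F_\omega)$, and everywhere $|U-\widetilde U|\leq|\widetilde U|\leq C\sqrt k\,n\,(|x|/\sqrt n)^k$. Hence $\|(U-\widetilde U)(Y^\theta)\|_2\to0$ as $n\to\infty$, uniformly in $\theta,\omega,\omega'$. Next,
\[
\|\nabla^k\widetilde U\|_{\HS}^2=\delta^2n\,\frac{k!}{n^k}\,k!\sum_T(\omega_T-\omega_T')^2\geq\delta^2n\,k!\cdot\frac{k!\,\ell}{n^k}.
\]
We have $k!\,\ell/n^k\to1$ and $(1+\frac1{2k})^k\leq e^{1/2}<2$. So Lemma~\ref{lem:CR} shows that $\Var U(Y^\theta)\geq\delta^2n/2$ for large $n$. This variance is the second derivative of $\Phi(\theta):=\log\int e^{-V_\omega-\theta U}$. Therefore
\begin{equation}\label{eq:hellinger}
\int\sqrt{g_\omega g_{\omega'}}=\exp\Bigl(\Phi(\tfrac12)-\frac{\Phi(0)+\Phi(1)}2\Bigr)\leq e^{-\delta^2n/16}.
\end{equation}

\textit{Step 4: passage to convex bodies.} Let $Y$ have density $g_\omega$, put $h_\omega:=h(Y)$, and define the origin-symmetric convex body
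\[
K_\omega:=\bigl\{g_\omega\geq e^{-h_\omega-2\sqrt n}\bigr\}=\bigl\{V_\omega\leq\E V_\omega(Y)+2\sqrt n\bigr\}.
\]
By \eqref{eq:hess} and the Poincar\'e inequality,
\[
\Var V_\omega(Y)\leq\tfrac43\,\E|\nabla V_\omega(Y)|^2=\tfrac43\,\E\Delta V_\omega(Y)\leq2n.
\]
Thus $|\log g_\omega(Y)+h_\omega|\leq2\sqrt n$ with probability at least $1/2$, which implies $\vol(K_\omega)\geq\frac12e^{h_\omega-2\sqrt n}$.

From $\frac38|x|^2\leq V_\omega(x)\leq\frac58|x|^2$ we get $h_\omega\geq\frac n2\log(8\pi/5)$, and we see that $K_\omega$ lies in the ball of radius $3\sqrt n$. So $K_\omega\in\mathcal K_n$ for large $n$. Finally, restricting the integral in \eqref{eq:hellinger} to $K_\omega\cap K_{\omega'}$ gives
\[
\vol(K_\omega\cap K_{\omega'})\leq e^{(h_\omega+h_{\omega'})/2+2\sqrt n-\delta^2n/16}\leq2e^{4\sqrt n-\delta^2n/16}\sqrt{\vol(K_\omega)\vol(K_{\omega'})}.
\]
For large $n$ this yields $\varrho(K_\omega,K_{\omega'})\geq\delta^2/20$. The lemma holds with $c_0:=c_1^2/20$.
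\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
(a) Put $\eta:=\varepsilon/6$ and let $n\geq C/\varepsilon$. By Theorem~\ref{thm:A}, every convex body $K$ satisfies $\varrho(K,\{p\leq0\})\leq\eta$ for some $p$ of degree at most $C\varepsilon^{-4}$. Lemma~\ref{lem:count} gives the upper bound. For the lower bound let $k$ be the largest even integer with $c_0k^{-7}\geq\varepsilon$. If $\varepsilon$ is small enough, then $k\geq2$ and $k-1\geq c\varepsilon^{-1/7}$. By Lemma~\ref{lem:family}, $\log N_n(\varepsilon)\geq n^{k-1}$ for large $n$.

(b) The upper bound is Theorem~\ref{thm:A}. For the lower bound let $j\in\{k+2,k+3\}$ be even and put $\eta:=c_0j^{-7}/6$. Suppose that $\Delta_k<\eta$. Then for large $n$ we may apply Lemma~\ref{lem:count} to the family that Lemma~\ref{lem:family} provides for the parameter $j$. We obtain
\[
\frac{n^j}{10\,j!}\leq C(n+1)^k\,n\log n,
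\]
which is false for large $n$ because $j\geq k+2$. Hence $\Delta_k\geq\eta\geq ck^{-7}$.
\end{proof}

\appendix
\section{Appendix: Polynomial approximation under strong log-concavity}

To keep the paper self-contained we prove Proposition~\ref{prop:jackson}. The result and the method are not ours: see \cite{GR,Sc}. The argument rests on the heat flow computation of Klartag and Putterman \cite{KP}.

Let $g$ be the difference between $f$ and its orthogonal projection onto $\Pol_m$ in the $L^2$-space of the law of $Y$. We may assume $\|g(Y)\|_2>0$. Put
\[
u_s(y):=\E[g(Y)\mid Y_s=y],\qquad\psi(s):=\E u_s(Y_s)^2.
\]
The functions $g$ and $u_s$ have polynomial growth, and $\psi>0$ because Gaussian convolution is injective. Let $e^{-V_s}$ be the density of $Y_s$ and $\mathcal L_s:=\Delta-\langle\nabla V_s,\nabla\rangle$. The density of $Y$ has Gaussian decay, so the identities of \cite[Section~2]{KP} apply to $g$. With all functions evaluated at $Y_s$, they read
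\[
\psi'=-\E|\nabla u_s|^2=\E[u_s\mathcal L_su_s],\qquad\psi''=\E(\mathcal L_su_s)^2+\E\langle\nabla^2V_s\nabla u_s,\nabla u_s\rangle.
\]
Since $\nabla^2V_s\succeq I/(\alpha+s)$, the Cauchy--Schwarz inequality gives $\psi''\geq\psi'^2/\psi-\psi'/(\alpha+s)$. Equivalently, the function $\Theta(s):=-(\alpha+s)\psi'(s)/\psi(s)$ is non-increasing.

Apply Lemma~\ref{lem:taylor} to $u_s$ with $j=m+1$. As $g$ is orthogonal to $\Pol_m$,
\[
\psi(s)=\E[g(Y)u_s(Y_s)]\leq\|g(Y)\|_2\sqrt{(m+1)!\,(\alpha/s)^{m+1}\,\psi(s)}.
\]
So $\psi(s)=O(s^{-m-1})$ as $s\to\infty$. If $\Theta(s_0)<m+1$ for some $s_0$, monotonicity would force a slower decay. Hence $\Theta\geq m+1$ everywhere, and integration gives
\begin{equation}\label{eq:decay}
\psi(s)\leq\|g(Y)\|_2^2\,(1+s/\alpha)^{-(m+1)}.
\end{equation}

Realize $Y_s=Y+B_s$ with an independent Brownian motion $B$, and let $s_i:=2^i\alpha/m$ for $i\geq0$. The variables $f_i:=\E[f(Y)\mid Y_{s_i}]$ and $g_i:=\E[g(Y)\mid Y_{s_i}]$ are reverse martingales for the same filtration. Put $f_{-1}:=f(Y)$ and $g_{-1}:=g(Y)$. The conditional law of $Y$ given $Y_s$ is $s^{-1}$-strongly log-concave, so
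\[
\|f_{i-1}-f_i\|_2\leq\|f(Y)-f_i\|_2\leq\sqrt{s_i}\,\|\nabla f(Y)\|_2.
\]
By \eqref{eq:decay} and Bernoulli's inequality, $\|g_{i-1}\|_2\leq\|g(Y)\|_2/(1+2^{i-2})$ for $i\geq1$. In particular $g_i\to0$ in $L^2$. Also $\|g_{i-1}-g_i\|_2\leq\|g_{i-1}\|_2$ for $i\geq0$. Orthogonality of martingale increments now yields
\begin{align*}
\|g(Y)\|_2^2=\E[f(Y)g(Y)]&=\sum_{i\geq0}\E\bigl[(f_{i-1}-f_i)(g_{i-1}-g_i)\bigr]\\
&\leq\sqrt{\frac\alpha m}\,\|\nabla f(Y)\|_2\,\|g(Y)\|_2\Bigl(1+\sum_{i\geq1}\frac{2^{i/2}}{1+2^{i-2}}\Bigr).
\end{align*}
The series converges, and Proposition~\ref{prop:jackson} follows.\qed

\end{document}
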